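\documentclass{amsart}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,bm,enumitem}
\usepackage{hyperref}

\def\epsilon{\varepsilon}
\def\NN{\mathbb{N}}
\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cR{\mathcal{R}}
\def\cU{\mathcal{U}}
\def\btau{\bm{\tau}}
\def\Aut{\operatorname{Aut}}
\def\Tr{\mathrm{Tr}}
\def\id{\mathrm{id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[theorem]

\title{The isomorphism problem for systems of finite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

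\begin{abstract}
Foreman, Rudolph and Weiss proved that isomorphism is a Borel relation on the transformations of rank one.
We show that it is complete analytic, hence not Borel, on the weakly mixing transformations of rank two.
We also prove a Jewett--Krieger theorem with control of the rank: an ergodic transformation of rank $r$ has a strictly ergodic model of topological rank at most $r+2$, and this bound is optimal for every $r$.
As consequences, minimal subshifts of finite topological rank can be measurably mixing, and measurable isomorphism is not Borel on the strictly ergodic subshifts of topological rank at most three.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{rank} of a measure preserving transformation is the least number of Rokhlin towers with which it can be approximated \cite{ORW82, Fer97}.
Finite rank is one of the strongest smallness conditions of ergodic theory: it forces zero entropy, finite spectral multiplicity and the loosely Bernoulli property.
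Minimal Cantor systems have a parallel invariant, the \emph{topological rank}, which counts the towers of clopen Kakutani--Rokhlin partitions.
Apart from odometers, the systems of finite topological rank are the minimal $\mathcal S$-adic subshifts with alphabets of bounded size \cite{DM08, DDMP21}; see also \cite{GL23}.
One would like to classify the members of these two classes, and to know how the classes are related.

For rank one much is known.
Gao and Hill \cite{GH16} described topological conjugacy of rank one subshifts.
Arbul\'u and Durand \cite{AD22} undertook a systematic classification of the minimal ones, which they call \emph{minimal Ferenczi subshifts}.
They computed their topological rank, which can be arbitrarily large, determined their strong orbit equivalence classes and studied their eigenvalues.
On the measurable side, Foreman, Rudolph and Weiss \cite{FRW11} proved that isomorphism of rank one transformations is a Borel relation, and Danilenko and Vieprik \cite{DV} later gave a criterion in terms of the cutting and stacking parameters.

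For general ergodic transformations no such criterion exists.
Following work of Hjorth \cite{Hjo01} and of Foreman and Weiss \cite{FW04}, it is shown in \cite{FRW11} that their isomorphism relation is complete analytic.
The same holds for diffeomorphisms \cite{FW22} and for Kakutani equivalence \cite{GK25}.
These constructions use more and more words at each stage and give no bound on the rank.
The positive result for rank one rests on King's weak closure theorem \cite{Kin86a}, which fails in rank two \cite{KL02}.
As far as we know, it has remained open on which side the transformations of finite rank lie.

Our main result answers this question: \emph{isomorphism is complete analytic on the weakly mixing transformations of rank two} (Theorem~\ref{t:main}).
So classification stops exactly at rank one.
In rank two there is no Borel criterion for isomorphism, and no complete invariant that can be computed and compared by Borel means.

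As in \cite{FRW11}, we attach transformations to trees in such a way that an infinite branch produces an isomorphism.
The mechanism is different.
A tree is turned into a countable system of linear equations on an infinite-dimensional torus $K$, each with possibly infinitely many terms.
Each equation is then turned into the requirement that a circle valued cocycle be a coboundary.
The cocycles are built by approximation by conjugation, in the spirit of Anosov and Katok \cite{AK70}, and this does not increase the rank.
The delicate point is to recover a solution in $K$ from an arbitrary isomorphism.
For this we work over a generic extension by the dihedral group $K \rtimes \{\pm 1\}$, and we read the solution as the commutator of the isomorphism with a reflection.
Nonabelian extensions are a classical source of spectral multiplicity \cite{Rob88}; here the reflection costs exactly one extra tower.
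The argument is also a short new proof that isomorphism of ergodic transformations is not Borel.

We then compare the two notions of rank.
An ergodic measure of a system of topological rank $d$ has rank at most $d$.
In the other direction, the Jewett--Krieger theorem \cite{Jew70, Kri72} provides strictly ergodic models, and Ormes \cite{Orm97} showed that models can be found in any strong orbit equivalence class allowed by the rational eigenvalues.
Neither theorem controls the number of towers.
We prove a version of Ormes' theorem which does (Theorem~\ref{t:model}).
In particular, \emph{every ergodic transformation of rank $r$ has a strictly ergodic model of topological rank at most $r+2$}.
The powers of the staircase transformation show that $r+2$ cannot be lowered (Proposition~\ref{p:optimal}).

Finite topological rank therefore imposes no measurable restriction beyond finite rank.
For example, mixing is known to be excluded under additional hypotheses, such as exact finite rank \cite{BKMS13, DMR23}.
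We obtain mixing minimal subshifts of topological rank three; to our knowledge no mixing example of finite topological rank was known.
Combining the two theorems, we find that measurable isomorphism is not Borel on the strictly ergodic subshifts of topological rank at most three (Corollary~\ref{c:subshifts}).

\subsection{Organization}

Section~\ref{s:prelim} collects the definitions and the known results that we use.
Section~\ref{s:ranktwo} contains the proof of the main theorem.
Topological models are constructed in Section~\ref{s:models}, which ends with the consequences for subshifts and with the optimality of the bound.

We write $\NN = \{0, 1, 2, \ldots\}$ and $\TT = \RR/\ZZ$.
The group of $3$-adic integers is $\ZZ_3$, and $O \colon \ZZ_3 \to \ZZ_3$ is the odometer $s \mapsto s+1$.
Compact groups carry their Haar measure.
Inequalities between vectors are meant entrywise, and identities between measurable maps hold almost everywhere.

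\section{Preliminaries}\label{s:prelim}

\subsection{Basics in ergodic theory}

A \emph{transformation} is an invertible measure preserving map of a standard nonatomic probability space $(X, \mu)$.
Transformations form a Polish group $\Aut(X)$ for the weak topology, which is the topology of strong convergence of the operators $f \mapsto f \circ T$ on $L^2(X)$.
If $X$ is a compact metric space, it is also the topology of convergence in measure.
We use three facts from \cite{Hal56}.
\begin{itemize}
\item The weakly mixing transformations form a $G_\delta$ set.
\item The conjugacy class of an aperiodic transformation is dense.
\item Every nonempty open subset of $\Aut([0,1])$ contains, for arbitrarily large $N$, a map which permutes cyclically, by translations, the dyadic intervals of length $2^{-N}$.
\end{itemize}

\subsection{Measurable rank}

A \emph{tower} of \emph{base} $B$ and \emph{height} $h$ is a family of disjoint sets $T^i B$, $0 \le i < h$, called \emph{levels}.
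For a finite partition $\cP$ and $\epsilon > 0$, let $\cR_r(\cP, \epsilon)$ be the set of transformations $T$ for which there are at most $r$ disjoint towers, of bases $B_u$ and heights $h_u$, and labels $P_{u,i} \in \cP$ such that
\begin{equation}\label{eq:rank}
\sum_u \sum_{0 \le i < h_u} \mu(T^i B_u \cap P_{u,i}) > 1 - \epsilon.
\end{equation}
The \emph{rank} of $T$ is the least $r$ such that $T$ belongs to every $\cR_r(\cP, \epsilon)$.
It suffices to check this for the pairs $(\cP_m, 1/m)$, where $(\cP_m)$ is any refining sequence of finite partitions which generates the $\sigma$-algebra.
Ergodic rotations of compact metric groups have rank one \cite{dJ76}, and transformations of rank one have simple spectrum \cite{Bax71}.

\begin{lemma}\label{l:open}
Each set $\cR_r(\cP, \epsilon)$ is open.
Hence the transformations of rank at most $r$ form a $G_\delta$ set.
\end{lemma}

\begin{proof}
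Suppose that $T$ satisfies \eqref{eq:rank}.
For $T' \in \Aut(X)$, let $B'_u$ be the set of $x \in B_u$ such that $T'^i x \in T^i B_u$ for $0 \le i < h_u$.
These sets are the bases of disjoint towers for $T'$, and $\mu(B_u \setminus B'_u) \to 0$ as $T' \to T$.
\end{proof}

\subsection{Topological rank}\label{ss:toprank}

\subsubsection{Kakutani--Rokhlin partitions}

Let $(Y, R)$ be a minimal homeomorphism of a Cantor set.
It is \emph{strictly ergodic} if it has a single invariant probability measure.
In that case it is a \emph{model} of the transformations to which it is measurably isomorphic.

A sequence of partitions of $Y$ into clopen towers is \emph{nested} if it is refining, it generates the topology, and the unions of the bases decrease to a point.
The least height then tends to infinity.
The \emph{topological rank} is the least $d$ for which there is a nested sequence with $d$ towers in each partition.
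Odometers have topological rank one and Sturmian subshifts have topological rank two.
A system of finite topological rank is conjugate to an odometer or to a subshift \cite{DM08}.

Given a nested sequence, let $h_m$ be the row vector of heights of the $m$th partition.
For $m < m'$, let $P_{m,m'}(b, b')$ be the number of passages of the tower $b'$ of the $m'$th partition through the tower $b$ of the $m$th one, so that $h_{m'} = h_m P_{m,m'}$.
The \emph{dimension group} is the direct limit of the ordered groups of integer row vectors under the matrices $P_{m,m'}$, with order unit $(h_m)$.
Two minimal Cantor systems are strongly orbit equivalent if and only if their dimension groups are unital order isomorphic, and in that case one is strictly ergodic if the other is \cite{HPS92, GPS95}.

\subsubsection{Directive sequences}

Here a \emph{directive sequence} is a sequence of morphisms $\btau = (\tau_n \colon \cA_{n+1}^\ast \to \cA_n^\ast)_{n \ge 0}$ over finite alphabets with the following properties.
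The alphabet $\cA_0$ has one letter and $\tau_0$ is nonerasing.
For each $n \ge 1$, the words $\tau_n(a)$ contain every letter of $\cA_n$ at least twice, and they all have the same first letter and the same last letter.

Put $H_n(a) = |\tau_0 \circ \dots \circ \tau_{n-1}(a)|$ and $\cL_n = \{(a, i) : a \in \cA_n,\ 0 \le i < H_n(a)\}$.
Define $\pi_n \colon \cL_{n+1} \to \cL_n$ as follows: if $\tau_n(a) = a_1 \ldots a_k$, then $(a, 0), (a,1), \ldots$ are sent, in this order, to
\[
(a_1, 0), \ldots, (a_1, H_n(a_1) - 1), (a_2, 0), \ldots, (a_k, H_n(a_k) - 1).
\]
The inverse limit $\Omega_{\btau}$ of the sets $\cL_n$ is a Cantor set.
It carries a minimal homeomorphism $\Theta$, the Vershik map, such that $(\Theta \omega)_n = (a, i+1)$ whenever $\omega_n = (a, i)$ and $i + 1 < H_n(a)$.
The coordinates form a nested sequence of partitions whose matrices are $M_{\tau_n}(a', a) = |\tau_n(a)|_{a'}$, the number of occurrences of $a'$ in $\tau_n(a)$.
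See \cite{HPS92}.

\subsection{Basics in descriptive set theory}

A subset of a Polish space is \emph{analytic} if it is a projection of a Borel set.
It is \emph{complete analytic} if, in addition, every analytic subset of $\NN^\NN$ is its preimage under a continuous map.
The complement of a complete analytic set is not analytic; in particular such a set is not Borel.

Let $\Sigma$ be the set of finite sequences of elements of $\NN$, with empty sequence $\varnothing$.
The \emph{children} of $\sigma \in \Sigma$ are the sequences $\sigma i$, $i \in \NN$.
A \emph{tree} is a nonempty subset of $\Sigma$ closed under taking prefixes.
Trees form a compact space $\Tr \subseteq \{0,1\}^\Sigma$.
A tree is \emph{ill-founded} if it contains all the prefixes of an infinite sequence, called a \emph{branch}.
The set of ill-founded trees is complete analytic \cite[Section 27.A]{Kec95}.

\section{Isomorphism of transformations of rank two}\label{s:ranktwo}

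Throughout this section $K = \TT^\Sigma$.
For $s$ in $\RR$ or in $\TT$, we denote by $s\, e_\sigma$ the element of $K$ whose coordinate $\sigma$ is $s$ modulo $1$ and whose other coordinates vanish.
We fix $a, a' \in K$ whose coordinates, taken all together with the number $1$, are rationally independent.

\subsection{Trees and linear equations}

Fix a sequence $(\sigma_n)_{n \ge 1}$ in $\Sigma$ such that each set $E_\sigma = \{n : \sigma_n = \sigma\}$ is infinite.
For a tree $t$ and $n \ge 1$, define a character $\chi_n^t \colon K \to \TT$ and a number $b_n \in \TT$ by
\[
\begin{aligned}
\chi_n^t(z) &= \sum_{i \le n,\ \sigma_n i \in t} z_{\sigma_n i}, & b_n &= 1/4, && \text{if } \sigma_n = \varnothing;\\
\chi_n^t(z) &= - z_{\sigma_n} + \sum_{i \le n,\ \sigma_n i \in t} z_{\sigma_n i}, \quad & b_n &= 0, && \text{if } \sigma_n \ne \varnothing.
\end{aligned}
\]
For fixed $n$, the character $\chi_n^t$ depends on finitely many coordinates of $t$.

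\begin{lemma}\label{l:tree}
Let $t$ be a tree.
\begin{enumerate}
\item If $t$ is ill-founded, there is $z \in K$ such that, for every $\sigma$, the equality $\chi_n^t(z) = b_n$ holds for all but finitely many $n \in E_\sigma$.
\item If there is $z \in K$ such that, for every $\sigma$, we have $\chi_n^t(z) - 2 b_n \to 0$ along $E_\sigma$, then $t$ is ill-founded.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose a branch.
Put $z_\sigma = 1/4$ if $\sigma$ is a prefix of it and $z_\sigma = 0$ otherwise.
A prefix of the branch has exactly one child which is a prefix, and any other sequence has none.
This gives the equalities.

For (2), the condition along $E_\varnothing$ shows that $\varnothing$ has a child $\sigma \in t$ with $z_\sigma \ne 0$.
If $\sigma \ne \varnothing$ and $z_\sigma \ne 0$, the condition along $E_\sigma$ shows that $\sigma$ has a child $\sigma' \in t$ with $z_{\sigma'} \ne 0$.
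By induction we obtain a branch.
\end{proof}

\subsection{A generic dihedral extension}

Let $H$ be the compact group $\{\pm 1\} \times K \times K$ with the product
\[
(\epsilon, k, y)(\epsilon', k', y') = (\epsilon \epsilon', k + \epsilon k', y + y').
\]
Put $I = [0,1]$, $X_0 = I \times \{\pm 1\} \times K$ and $X = I \times H = X_0 \times K$.
We write $\mu$ for the product measure on $X_0$ and on $X$.
For $z \in K$, define transformations $S_z$, $\iota$ of $X_0$ and $V$ of $X$ by
\[
S_z(\omega, \epsilon, k) = (\omega, \epsilon, k + z), \qquad
\iota(\omega, \epsilon, k) = (\omega, -\epsilon, -k), \qquad
V(x, y) = (x, y + a).
\]

Let $\cC$ be the set of skew products
\[
T(\omega, h) = (R \omega, h \varphi(\omega)), \qquad (\omega, h) \in I \times H,
\]
where $R \in \Aut(I)$ and $\varphi \colon I \to H$ is measurable.
With the weak topology for $R$ and convergence in measure for $\varphi$, it is a Polish space, and the inclusion $\cC \to \Aut(X)$ is continuous.
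Each $T \in \cC$ commutes with the left translations of $H$.
It can therefore be written
\begin{equation}\label{eq:U}
T(x, y) = (U x, y + \psi_0(x)), \qquad (x, y) \in X_0 \times K,
\end{equation}
where $U \in \Aut(X_0)$ commutes with $\iota$ and with every $S_z$, and $\psi_0(x)$ depends only on the coordinate $\omega$ of $x$.

Let $g \in H$ and let $q$ be a power of $2$.
We say that $T$ is \emph{cyclic of order $q$ with holonomy $g$} if $R$ permutes cyclically, by translations, the dyadic intervals of length $1/q$, the map $\varphi$ is constant on each of them, and
\[
\varphi(\omega) \varphi(R \omega) \cdots \varphi(R^{q-1} \omega) = g, \qquad \omega \in [0, 1/q).
\]

\begin{lemma}\label{l:dense}
The following sets are dense in $\cC$:
\begin{enumerate}
\item for given $g \in H$ and $m \ge 1$, the cyclic elements with holonomy $g$ and order at least $2^m$;
\item the weakly mixing elements.
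\end{enumerate}
\end{lemma}

\begin{proof}
For (1), approximate $\varphi$ by a dyadic step function and $R$ by a cyclic permutation of much shorter dyadic intervals.
Then modify the step function on one of these intervals so that the holonomy becomes $g$.

For (2), we first exhibit one weakly mixing element.
Identify $I$ with $H^\ZZ$ as a probability space, let $R$ be the shift and let $\varphi(\omega) = \omega_0$.
The $H$-coordinates of the points $T^n(\omega, h)$, $n \in \ZZ$, are independent and determine $(\omega, h)$.
So $T$ is a Bernoulli shift.

Conjugating this example by elements of $\Aut(I)$, we can place $R$ in any nonempty open set.
Conjugating further by $(\omega, h) \mapsto (\omega, h \xi(\omega))$ replaces $\varphi$ by $\xi^{-1} \cdot \varphi \cdot (\xi \circ R)$.
If $\xi$ is defined level by level on a tower for $R$, this function can be made equal to any prescribed one on all levels but the last.
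Rokhlin's lemma ends the proof.
\end{proof}

\begin{proposition}\label{p:generic}
There exists $T \in \cC$ with the following properties, where $U$ is given by \eqref{eq:U}.
\begin{enumerate}
\item $T$ is weakly mixing, and both $T$ and $T \times O$ have rank at most two.
\item $T^q \to V$ as $q$ tends to infinity along some sequence of powers of $2$.
\item For every measure preserving map $\Phi_0 \colon X_0 \to X_0$ commuting with $U$, there is $z \in K$ such that $\Phi_0 \circ \iota = S_z \circ \iota \circ \Phi_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We show that these properties hold for a generic $T \in \cC$, in the sense of Baire.
Weak mixing is generic by Lemma~\ref{l:dense}.

\begin{claim}
For a generic $T$, both $T$ and $T \times O$ have rank at most two.
\end{claim}

Let $\cP_m$ be the product of the partition of $I$ into dyadic intervals of length $2^{-m}$ with the $m$th term of a refining and generating sequence of finite partitions of $H$.
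Let $T$ be cyclic of order $q \ge 2^m$ with holonomy $g = (1, a, a')$.
By Lemmas~\ref{l:open} and~\ref{l:dense}, it is enough to check that $T \in \cR_2(\cP_m, 1/m)$.

Put $J = [0, 1/q)$.
The space $X$ is a tower of base $J \times H$ and height $q$, and on the base $T^q$ is the map $\id \times \rho$, where $\rho(h) = hg$.
On each of the two halves $\{\epsilon\} \times K \times K$ of $H$, the map $\rho$ is the rotation by $(\epsilon a, a')$.
This rotation is ergodic, hence of rank one.
For $(\omega, h) \in J \times H$, the list of the atoms of $\cP_m$ containing $T^i(\omega, h)$, $0 \le i < q$, depends only on $h$.
It defines a finite partition $\cQ$ of $H$.
Taking one tower in each half of $H$, we get $\rho \in \cR_2(\cQ, 1/m)$, with bases $B_\pm$ and heights $h_\pm$, say.
The towers for $T$ of bases $J \times B_\pm$ and heights $q h_\pm$ show that $T \in \cR_2(\cP_m, 1/m)$.

For $T \times O$, replace $H$ by $H \times \ZZ_3$ in this argument.
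The two rotations become the rotations of $K \times K \times \ZZ_3$ by $(\pm a, a', q)$, which are ergodic because $q$ is prime to $3$.
The claim is proved.

\medskip

If $T$ is cyclic of order $q$ with holonomy $g$, then $T^q(\omega, h) = (\omega, h g_\omega)$ with $g_\omega$ conjugate to $g$.
The element $(1, 0, a)$ is central, the conjugates of $(1, a, 0)$ are $(1, \pm a, 0)$, and the conjugates of $(-1, 0, 0)$ have first coordinate $-1$.
Let $\cH \subseteq L^2(X_0)$ be the space of functions of $(\omega, \epsilon)$.
For these three holonomies we obtain, respectively,
\begin{align}
f \circ T^q &= f \circ V, && f \in L^2(X); \label{eq:lim1}\\
f \circ U^q + f \circ U^{-q} &= f \circ S_a + f \circ S_{-a}, && f \in L^2(X_0); \label{eq:lim2}\\
f \circ U^q &= f \circ \iota, && f \in \cH. \label{eq:lim3}
\end{align}
Fix one of these identities, a dense sequence of functions $f$ and $m \ge 1$.
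Consider the set of $T \in \cC$ such that, for some power of two $q \ge 2^m$, the identity holds with an error of norm less than $1/m$ for the first $m$ functions.
This set is open, and it is dense by Lemma~\ref{l:dense}.
So, for a generic $T$, each of the three identities holds in the limit along its own sequence of powers of $2$.
In particular we have (2).

It remains to deduce (3).
The operator $f \mapsto f \circ \Phi_0$ commutes with composition by the powers of $U$.
By the limit form of \eqref{eq:lim2}, it commutes with $f \mapsto f \circ S_a + f \circ S_{-a}$.
The eigenspace of the latter for the eigenvalue $2$ consists of the $S_a$-invariant functions, so it is $\cH$.
Hence $f \circ \Phi_0 \in \cH$ for every $f \in \cH$.
Applying the limit form of \eqref{eq:lim3} to $f \circ \Phi_0$ and to $f$, we get
\[
f \circ \Phi_0 \circ \iota = \lim f \circ \Phi_0 \circ U^q = \lim f \circ U^q \circ \Phi_0 = f \circ \iota \circ \Phi_0.
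\]
Thus $\Phi_0(\iota x)$ and $\iota \Phi_0(x)$ have the same coordinates $(\omega, \epsilon)$, and $\Phi_0(\iota x) = S_{z(x)} \iota \Phi_0(x)$ for a unique $z(x) \in K$.
Since $U$ commutes with $\Phi_0$, with $\iota$ and with every $S_z$, the function $z(x)$ is $U$-invariant.
It is constant because $U$ is ergodic.
\end{proof}

\subsection{The cocycles attached to a tree}

Fix $T$, $U$ and $\psi_0$ as in Proposition~\ref{p:generic}.
A \emph{cocycle} is a measurable map $\psi \colon X_0 \to K$.
We put
\[
T_\psi(x, y) = (U x, y + \psi(x)), \qquad
\psi^{(q)} = \sum_{0 \le i < q} \psi \circ U^i, \qquad
\partial \psi = \psi \circ U - \psi.
\]
Choose positive weights $c_\sigma$ of sum $1$.
For $z \in K$, let $|z| = \sum_\sigma c_\sigma \operatorname{dist}(z_\sigma, 0)$, and let $\|\psi\| = \int |\psi| \, d\mu$.
The distance $\|\psi - \psi'\|$ is complete and defines convergence in measure, and the map $\psi \mapsto T_\psi$ is continuous.

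Let $\cG$ be the set of cocycles $\psi$ such that $T_\psi$ is weakly mixing and both $T_\psi$ and $T_\psi \times O$ have rank at most two.
It is a $G_\delta$ set, so its topology is given by a complete metric $d_\cG$.
For every cocycle $F$, the map $(x, y) \mapsto (x, y + F(x))$ conjugates $T = T_{\psi_0}$ to $T_{\psi_0 + \partial F}$.
Hence $\psi_0 + \partial F \in \cG$.
Moreover, along the sequence of Proposition~\ref{p:generic}(2),
\begin{equation}\label{eq:rigid}
U^q \to \id, \qquad \|F \circ U^q - F\| \to 0, \qquad \|(\psi_0 + \partial F)^{(q)} - a\| \to 0.
\end{equation}

A \emph{parameter} is a pair $p = (t, j) \in \Tr \times \{0, 1\}$.
We construct integers $q_n$, independent of $p$, and cocycles
\[
\psi_n^p = \psi_0 + \partial f_1^p + \dots + \partial f_n^p,
\]
where each $f_n^p$ depends only on $j$ and on finitely many coordinates of $t$.
Start with $q_0 = 1$ and $\psi_0^p = \psi_0$.
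At step $n \ge 1$ there are finitely many cocycles $\psi_{n-1}^p$.
So we can choose $q_n$ in the sequence of Proposition~\ref{p:generic}(2) so large that, for all $p$:
\begin{enumerate}[label=(\roman*)]
\item $q_n \ge 2^n q_{n-1}$;
\item $\|(\psi_{n-1}^p)^{(q_n)} - a\| \le 2^{-n}$;
\item every $\psi \in \cG$ with $\|\psi - \psi_{n-1}^p\| \le 2/q_n$ satisfies $d_\cG(\psi, \psi_{n-1}^p) \le 2^{-n}$.
\end{enumerate}
Let $A_n = [0, q_n^{-2}] \times \{\pm 1\} \times K \subseteq X_0$.
For $x \in X_0$, let $\ell_n(x)$ be the least $\ell \ge 0$ such that $U^{-\ell} x \in A_n$, and let $w_n(x)$ be the $K$-coordinate of $U^{-\ell_n(x)} x$.
The maps $S_z$ and $\iota$ commute with $U$ and preserve $A_n$.
So they preserve $\ell_n$, and
\begin{equation}\label{eq:equivariance}
w_n \circ S_z = w_n + z, \qquad w_n \circ \iota = - w_n.
\end{equation}
Writing $\{s\}$ for the representative of $s \in \TT$ in $[0,1)$, we define
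\begin{equation}\label{eq:fn}
u_n^p = \chi_n^t \circ w_n - j b_n, \qquad
f_n^p = \frac{\ell_n \, \{u_n^p\}}{q_n} \, e_{\sigma_n}.
\end{equation}
This completes step $n$.

\begin{lemma}\label{l:limit}
The cocycles $\psi_n^p$ converge to a cocycle $\psi^p \in \cG$ which depends continuously on $p$, and
\begin{equation}\label{eq:sums}
\big\| (\psi^p)^{(q_n)} - a - u_n^p \, e_{\sigma_n} \big\| \to 0 \qquad \text{as } n \to \infty.
\end{equation}
\end{lemma}

\begin{proof}
If $U x \notin A_n$, then $\ell_n(U x) = \ell_n(x) + 1$ and $w_n(U x) = w_n(x)$, whence $|\partial f_n^p(x)| \le 1/q_n$.
Thus $\|\partial f_n^p\| \le 1/q_n + \mu(A_n) \le 2/q_n$.
By (iii), the sequence $(\psi_n^p)$ is Cauchy for $d_\cG$, uniformly in $p$.
This proves the first assertion.

If none of the points $U x, \ldots, U^{q_n} x$ lies in $A_n$, then
\[
(\partial f_n^p)^{(q_n)}(x) = f_n^p(U^{q_n} x) - f_n^p(x) = u_n^p(x) \, e_{\sigma_n}.
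\]
The other points $x$ form a set of measure at most $1/q_n$.
By (ii), the norm in \eqref{eq:sums} is therefore at most $2^{-n} + 1/q_n + q_n \sum_{m > n} 2/q_m$.
This tends to $0$ by (i).
\end{proof}

\subsection{Isomorphism is not Borel in rank two}

We write $T_{t,j}$ for $T_{\psi^p}$, where $p = (t, j)$.
Fix an infinite set $\Lambda$ of integers on which $n \mapsto \sigma_n$ is injective.
Along $\Lambda$ we have $\|u_n^p e_{\sigma_n}\| \le c_{\sigma_n} \to 0$.
So \eqref{eq:rigid} and \eqref{eq:sums} give
\begin{equation}\label{eq:V}
T_{t,j}^{q_n} \to V \qquad \text{as } n \to \infty \text{ in } \Lambda.
\end{equation}

\begin{proposition}\label{p:reduction}
For a tree $t$, the following are equivalent.
\begin{enumerate}
\item $t$ is ill-founded.
\item $T_{t,0}$ and $T_{t,1}$ are isomorphic.
\item $T_{t,0} \times O$ and $T_{t,1} \times O$ are isomorphic.
\item $T_{t,1}$ is a factor of $T_{t,0}$.
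\end{enumerate}
\end{proposition}

\begin{proof}
We omit $t$ from the superscripts.

Assume (1) and let $z$ be given by Lemma~\ref{l:tree}(1).
By \eqref{eq:equivariance} and \eqref{eq:fn}, we have $f_n^1 \circ S_z = f_n^0$ whenever $\chi_n(z) = b_n$.
Hence every coordinate of
\[
F = \sum_{n \ge 1} (f_n^1 \circ S_z - f_n^0)
\]
is a finite sum.
As $S_z$ commutes with $U$ and $\psi_0 \circ S_z = \psi_0$, we get $\psi^1 \circ S_z - \psi^0 = \partial F$.
So $(x, y) \mapsto (S_z x, y + F(x))$ is an isomorphism from $T_{t,0}$ to $T_{t,1}$.
This gives (2), which obviously implies (3).

Assume (3).
Along a subsequence of $\Lambda$, the integers $q_n$ converge in $\ZZ_3$ to some $\zeta$, which is a unit because they are powers of $2$.
By \eqref{eq:V}, the isomorphism commutes with the translation of the last two coordinates of $X_0 \times K \times \ZZ_3$ by $(a, \zeta)$.
The multiples of $(a, \zeta)$ are dense in $K \times \ZZ_3$.
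So the isomorphism commutes with all translations of the last coordinate, and its component in $X$ does not depend on that coordinate.
This component is a factor map from $T_{t,0}$ to $T_{t,1}$, which proves (4).

Finally assume (4), and let $\Phi$ be a measure preserving map with $\Phi \circ T_{t,0} = T_{t,1} \circ \Phi$.
By \eqref{eq:V}, it commutes with $V$.
A $V$-invariant function of $(x,y)$ depends only on $x$, and therefore
\[
\Phi(x, y) = (\Phi_0(x), y + F(x)).
\]
Here $\Phi_0$ preserves the measure and commutes with $U$, and $\psi^1 \circ \Phi_0 - \psi^0 = \partial F$.
Summing this equation along orbits gives
\[
(\psi^1)^{(q_n)} \circ \Phi_0 - (\psi^0)^{(q_n)} = F \circ U^{q_n} - F,
\]
which tends to $0$ in measure by \eqref{eq:rigid}.
Fix $\sigma \in \Sigma$ and look at the coordinate $\sigma$.
By \eqref{eq:sums}, the functions
\[
\xi_n = u_n^1 \circ \Phi_0 - u_n^0 = \chi_n(w_n \circ \Phi_0 - w_n) - b_n
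\]
tend to $0$ in measure along $E_\sigma$.
The same is true of $\xi_n \circ \iota$.

By Proposition~\ref{p:generic}(3), there is $z \in K$, independent of $\sigma$, such that $\Phi_0 \circ \iota = S_z \circ \iota \circ \Phi_0$.
From \eqref{eq:equivariance} we get $w_n \circ \Phi_0 \circ \iota = z - w_n \circ \Phi_0$, and hence
\[
\xi_n + \xi_n \circ \iota = \chi_n(z) - 2 b_n.
\]
These constants therefore tend to $0$ along every $E_\sigma$.
Lemma~\ref{l:tree}(2) gives (1).
\end{proof}

\begin{theorem}\label{t:main}
The set of pairs of isomorphic weakly mixing transformations of rank two is a complete analytic subset of $\Aut(X) \times \Aut(X)$.
In particular, it is not Borel.
\end{theorem}

\begin{proof}
The weakly mixing transformations of rank two form a Borel set by Lemma~\ref{l:open}, and the isomorphic pairs form a projection of a closed set.
So the set in the statement is analytic.

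By Lemma~\ref{l:limit}, the map $t \mapsto (T_{t,0}, T_{t,1})$ is continuous, and each $T_{t,j}$ is weakly mixing and of rank at most two.
Its factor $U$ commutes with $S_a$ and $\iota$, which do not commute with each other.
Since a unitary operator with simple spectrum has an abelian commutant, neither $U$ nor $T_{t,j}$ has simple spectrum.
So the rank is exactly two.
By Proposition~\ref{p:reduction}, the preimage of our set under the above map is the set of ill-founded trees.
\end{proof}

\section{Models of finite topological rank}\label{s:models}

The idea of the construction is to keep the $r$ towers given by the measurable rank, after shortening them slightly, and to fill the gaps between their successive occurrences with the much shorter towers of a given Cantor system.

\subsection{Towers with regular names}

\begin{lemma}\label{l:towers}
Let $T$ be ergodic of rank at most $r$, let $\cQ$ be a finite partition, $0 < \eta < 1$ and $L \ge 1$.
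There are at most $r$ disjoint towers of total measure greater than $1 - \eta$, with bases $B_u$ of positive measure and heights $L_u \ge L$, such that for all $x, x' \in B_u$:
\begin{enumerate}[label=(\alph*)]
\item $T^i x$ and $T^i x'$ lie in the same atom of $\cQ$ for all $0 \le i < L_u$, with at most $\eta L_u$ exceptions;
\item if $A$ is a union of atoms of $\cQ$ and $0 \le s \le s' \le L_u$ are integers, then the number of $i \in [s, s')$ with $T^i x \in A$ differs from $(s' - s) \mu(A)$ by at most $\eta L_u$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the ergodic theorem, there are $L_0$ and a set $G$ with $\mu(G) > 1 - \eta/3$ having the following property.
For $x \in G$, $\ell \ge 0$ and $A$ as in (b), the numbers of visits of the orbit of $x$ to $A$ during $[0, \ell)$ and during $[-\ell, 0)$ differ from $\ell \mu(A)$ by at most $\eta \ell / 4 + L_0$.
We may assume that $L \ge 4 L_0 / \eta$.

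Put $\epsilon = \eta^2/12$.
Refine $\cQ$ into a partition whose atoms have measure less than $\epsilon/(rL)$, and take towers satisfying \eqref{eq:rank} for it.
The towers of height less than $L$ contribute less than $\epsilon$ to the sum; discard them.
In the others, call $\{T^i x : 0 \le i < L_u\}$ the fibre of $x \in B_u$.
Discard the fibres which miss $G$, and those in which more than $\eta L_u/2$ points are outside the label of their level.
Each of these two families has measure at most $\eta/3$.
The remaining fibres have measure greater than $1 - 2\epsilon - 2\eta/3 > 1 - \eta$, and they satisfy (a) and (b).
Finally discard the towers which have become null.
\end{proof}

\subsection{A realization theorem with rank constraints}

\begin{theorem}\label{t:model}
Let $(Y, R)$ be a strictly ergodic Cantor system of topological rank $d$ and let $T$ be an ergodic transformation of rank $r$.
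Suppose that every root of unity which is a continuous eigenvalue of $(Y, R)$ is an eigenvalue of $T$.
Then there is a directive sequence $\btau$, with alphabets of at most $d + r$ letters, such that $\Omega_{\btau}$ is strongly orbit equivalent to $(Y, R)$ and is a model of $T$.
\end{theorem}

\begin{proof}
Take a nested sequence of partitions of $Y$ whose towers are indexed by an alphabet $D$ with $d$ letters, and fix a letter $\ast \in D$.
Let $h_m$ and $P_{m,m'}$ be as in Section~\ref{ss:toprank}.
Let $\nu_m$ be the column vector of the measures of the bases.
It is positive, $h_m \nu_m = 1$, and unique ergodicity gives
\begin{equation}\label{eq:ue}
P_{m,m'}(\cdot, b) / h_{m'}(b) \to \nu_m \quad \text{as } m' \to \infty, \qquad b \in D.
\end{equation}
Let $g_m$ be the greatest common divisor of the entries of $h_m$.
Then $\exp(2 \pi i / g_m)$ is a continuous eigenvalue of $R$, hence an eigenvalue of $T$.

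\begin{claim}\label{cl:fill}
Given $m$ and $\delta > 0$, there is $N$ such that every multiple $\ell \ge N$ of $g_m$ can be written $\ell = h_m c(\ell)$, where $c(\ell)$ is a column vector of positive integers with $c(\ell) \le (1 + \delta) \ell \nu_m$.
\end{claim}

Indeed, $\ell - h_m \lfloor \ell \nu_m \rfloor$ is a bounded multiple of $g_m$.
So it equals $h_m c'$ for a bounded integer vector $c'$, and we take $c(\ell) = \lfloor \ell \nu_m \rfloor + c'$.

\medskip

Let $(X, \mu)$ be the space on which $T$ acts.
A \emph{tiling} with alphabet $\cA$ and heights $H(a)$ is a measurable partition of $X$ into towers of bases $B(a)$ and heights $H(a)$, $a \in \cA$.
It cuts almost every orbit into segments, called \emph{tiles}, which carry letters of $\cA$.
We identify it with the map $\kappa$ equal to $(a, i)$ on $T^i B(a)$.
In the setting of Claim~\ref{cl:fill}, to \emph{fill} an orbit segment of length $\ell$ means to cut it, in a fixed order, into $c(\ell)_b$ tiles of letter $b$ and length $h_m(b)$, for $b \in D$.

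Put $\delta_n = 10^{-n}$ and fix a refining sequence $(\cP_n)$ of finite partitions of $X$ which separates points.
For each $n \ge 1$ we construct an integer $m_n$, an alphabet $\cA_n \supseteq D$ with at most $d + r$ letters, a nonnegative integer matrix $C_n$ indexed by $D \times \cA_n$ whose restriction to $D \times D$ is the identity, and a tiling $\kappa_n$ with heights $H_n = h_{m_n} C_n$.
The column vector $\mu_n$ of the measures of its bases $B_n(a)$ will be positive and will satisfy
\begin{equation}\label{eq:invariant}
C_n \mu_n \le (1 + \delta_n) \nu_{m_n}.
\end{equation}
The morphism $\tau_n$ is defined in passing from $n$ to $n+1$.

To start, let $m_1 = 1$ and $\cA_1 = D$, and let $\tau_0(b)$ have length $h_1(b)$.
Apply Claim~\ref{cl:fill} to $(1, \delta_1)$.
Choose a set of positive measure whose return times are multiples of $g_1$ and at least $N$, and fill the segments between successive visits to it.
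This defines $\kappa_1$, and \eqref{eq:invariant} follows from Kac's formula.

Now suppose that step $n$ is done, and write $\delta = \delta_n$ and $m = m_n$.

\smallskip

\emph{The short words.}
We have $(1 - 2\delta) C_n \mu_n < \nu_m$ by \eqref{eq:invariant}.
By \eqref{eq:ue}, we can choose $m' = m_{n+1} > m$ so large that, for each $b \in D$, the vector $v_b = \lceil (1 - 2\delta) h_{m'}(b) \mu_n \rceil$ has entries at least $2$ and satisfies $C_n v_b \le P_{m,m'}(\cdot, b)$.
Add the vector $P_{m,m'}(\cdot, b) - C_n v_b$ to the entries of $v_b$ indexed by $D$, and call the result $F_n(\cdot, b)$.
This defines a matrix $F_n$ indexed by $\cA_n \times D$ such that
\begin{equation}\label{eq:F}
C_n F_n = P_{m,m'}, \qquad F_n c \ge (1 - 2\delta) (h_{m'} c) \, \mu_n \quad \text{for every } c \ge 0.
\end{equation}
For $b \in D$, let $\tau_n(b)$ be a word which starts and ends with $\ast$ and contains each $a \in \cA_n$ exactly $F_n(a, b)$ times.

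\smallskip

\emph{The new tiling.}
Let $N$ and $c(\cdot)$ be given by Claim~\ref{cl:fill} for $(m', \delta_{n+1})$, and put $g = g_{m'}$.
Choose $\phi \colon X \to \ZZ/g\ZZ$ with $\phi \circ T = \phi + 1$.
After adding a constant to $\phi$, the set $E = B_n(\ast) \cap \{\phi = 0\}$ has positive measure.
Apply Lemma~\ref{l:towers} to the partition generated by $\kappa_n$, $\phi$ and $\cP_n$, with
\[
\eta < \frac{\delta}{2} \min\big(\mu(E), \min_a \mu_n(a)\big), \qquad
L \ge \frac{2}{\delta} \max\big(N, g, \max_a H_n(a)\big).
\]
Index the resulting towers by a set $\cU$ disjoint from $D$, and put $\cA_{n+1} = D \cup \cU$.
By (a), the function $\phi$ is constant on each $B_u$.

For $u \in \cU$, fix $x_u \in B_u$ whose orbit is tiled by $\kappa_n$.
By (b), there is $s_u \in [\delta L_u, 2 \delta L_u)$ such that $T^{s_u} x_u \in E$.
Let $H_{n+1}(u)$ be a multiple of $g$ in $[(1 - 3\delta) L_u, (1 - 2\delta) L_u]$, and put
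\[
B_{n+1}(u) = T^{s_u} B_u, \qquad C_{n+1}(\cdot, u) = c(H_{n+1}(u)).
\]
These bases and heights define disjoint towers, contained in the previous ones.
Their bases lie in $\{\phi = 0\}$ and their heights are multiples of $g$.
So the gaps that they leave in an orbit have lengths which are multiples of $g$, and these lengths are at least $\min s_u \ge N$.
Filling the gaps, we obtain the tiling $\kappa_{n+1}$.
Every orbit is now cut into gaps and tiles with letters in $\cU$.
For such a segment of length $\ell$, the columns of $C_{n+1}$ indexed by its tiles add up to $c(\ell) \le (1 + \delta_{n+1}) \ell \nu_{m'}$.
Kac's formula gives \eqref{eq:invariant} for $n+1$.

\smallskip

\emph{The long words.}
Let $u \in \cU$ and $H = H_{n+1}(u)$.
Let $w$ be the word formed by the letters of the $\kappa_n$-tiles of the orbit of $T^{s_u} x_u$ which start at time $0$ or later and are completed by time $(1 - 4\delta) H$.
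It starts with $\ast$, and these tiles have total length at least $(1 - 5\delta) H$.
By (b) and \eqref{eq:F}, for every $a \in \cA_n$,
\[
|w|_a \le (1 - 4\delta) H \mu_n(a) + \eta L_u < (1 - 2\delta) H \mu_n(a) \le (F_n c(H))_a.
\]
We can therefore extend $w$ to the right into a word $\tau_n(u)$ which ends with $\ast$ and contains each $a$ exactly $(F_n c(H))_a$ times.
This completes step $n+1$.

\smallskip

The morphisms $\tau_n$ form a directive sequence $\btau$, and by construction
\[
C_n F_n = P_{m_n, m_{n+1}}, \qquad F_n C_{n+1} = M_{\tau_n}, \qquad h_{m_n} C_n = H_n.
\]
In particular $H_n M_{\tau_n} = H_{n+1}$, so the vectors $H_n$ are the heights associated with $\btau$.
The same relations say that the maps $C_n$ and $F_n$ induce mutually inverse unital order isomorphisms between the dimension groups of $Y$ and $\Omega_{\btau}$.
Hence $\Omega_{\btau}$ is strongly orbit equivalent to $Y$, and it is strictly ergodic.

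It remains to identify its invariant measure.
Let $x \in B_u$ and $0 \le i < (1 - 5\delta_n) H_{n+1}(u)$, and put $x' = T^{s_u + i} x$.
The definition of $\tau_n(u)$ gives $\pi_n(\kappa_{n+1}(x')) = \kappa_n(T^{s_u + i} x_u)$.
By (a), except for at most $\eta L_u$ values of $i$, the points $x'$ and $T^{s_u + i} x_u$ have the same image under $\kappa_n$ and lie in the same atom of $\cP_n$.
So there is a set of measure at least
\[
(1 - \eta)\big((1 - 5\delta_n)(1 - 3\delta_n) - \eta\big) \ge 1 - 10 \delta_n
\]
on which $\pi_n \circ \kappa_{n+1} = \kappa_n$ and on which $\kappa_{n+1}$ determines the atom of $\cP_n$.
By the Borel--Cantelli lemma, almost every $x$ belongs to these sets for all large $n$.
For such $x$ there is a unique $\theta(x) \in \Omega_{\btau}$ with $\theta(x)_n = \kappa_n(x)$ for all large $n$.
The map $\theta$ is measurable, and it is injective because $(\cP_n)$ is refining and separates points.

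Since $\min H_n \to \infty$, almost every $x$ lies below the top level of its $\kappa_n$-tower for infinitely many $n$.
For all large such $n$ we have $\theta(Tx)_n = (\Theta \theta(x))_n$.
Hence $\theta \circ T = \Theta \circ \theta$, and $\theta$ is an isomorphism between $T$ and $\Theta$, the latter being equipped with its unique invariant measure.
\end{proof}

\subsection{Consequences for subshifts}

A Sturmian subshift is strictly ergodic, has topological rank two, and has no root of unity other than $1$ as an eigenvalue.
Taking it for $Y$, we obtain the following.

\begin{corollary}\label{c:JK}
Every ergodic transformation of rank $r$ has a strictly ergodic model of topological rank at most $r+2$.
Thus an ergodic transformation has finite rank if and only if it has a model of finite topological rank.
\end{corollary}

For instance, every aperiodic minimal Ferenczi subshift is measurably isomorphic to a system of topological rank at most three, however large its own topological rank is.
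Mixing transformations of rank one exist \cite{Orn72, Ada98}, and their models cannot be odometers.
This gives the next statement.

\begin{corollary}
Every Sturmian subshift is strongly orbit equivalent to a subshift of topological rank at most three whose unique invariant probability measure is mixing.
\end{corollary}

The directive sequences whose alphabets are contained in $\{1, 2, 3\}$ form a Polish space, as a closed subset of a product of countable discrete spaces.
Let $\cD$ be the set of those $\btau$ for which $\Omega_{\btau}$ is conjugate to a subshift and strongly orbit equivalent to $O$.
These subshifts are strictly ergodic and have topological rank at most three.

\begin{corollary}\label{c:subshifts}
There is no Borel set $\mathcal B$ of pairs of directive sequences such that, for all $\btau, \btau' \in \cD$, the systems $\Omega_{\btau}$ and $\Omega_{\btau'}$ are measurably isomorphic if and only if $(\btau, \btau') \in \mathcal B$.
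\end{corollary}

\begin{proof}
The set $\cD$ is analytic.
Indeed, $\Omega_{\btau}$ is conjugate to a subshift if and only if, for some $n$ and every $m$, there is $N$ such that the coordinates $(\Theta^i \omega)_n$, $|i| \le N$, determine $\omega_m$.
This is a Borel condition on $\btau$.
Strong orbit equivalence is the existence of an isomorphism between two countable ordered groups, which is an analytic condition.
Likewise, the set of pairs $(t, \btau) \in \Tr \times \cD$ such that $\Omega_{\btau}$ is a model of $T_{t,j} \times O$ is analytic, since an isomorphism is a sequence of finite measurable partitions subject to Borel conditions.

The transformation $T_{t,j} \times O$ is ergodic, has rank at most two by Lemma~\ref{l:limit}, and does not have discrete spectrum.
Theorem~\ref{t:model}, applied with $Y = \ZZ_3$ and $d = 1$, shows that it has a model $\Omega_{\btau}$ with $\btau \in \cD$.
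Suppose that $\mathcal B$ exists.
By Proposition~\ref{p:reduction}, a tree $t$ has no branch if and only if there is $(\btau, \btau') \in \cD^2 \setminus \mathcal B$ such that $\Omega_{\btau}$ and $\Omega_{\btau'}$ are models of $T_{t,0} \times O$ and $T_{t,1} \times O$.
The complement of the set of ill-founded trees would then be analytic, which is false.
\end{proof}

The systems of topological rank one are odometers, which are classified by their eigenvalues.
We do not know whether measurable isomorphism is Borel in topological rank two.

\subsection{An example where two extra towers are needed}

The \emph{staircase} is the rank one transformation in which the $n$th tower is cut into $n+1$ columns of equal width, numbered $0, \ldots, n$, and $i$ spacers are placed above column $i$.
It is mixing \cite{Ada98}.
That its $r$th power has rank $r$ is a special case of a theorem of King \cite{Kin86b}; this also follows from the proof below.

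\begin{proposition}\label{p:optimal}
Let $T$ be the staircase and $r \ge 1$.
Then $T^r$ has rank $r$ and has no model of topological rank at most $r+1$.
\end{proposition}

\begin{proof}
Let $\ell_n$ be the height of the $n$th tower of the construction, so that $\ell_{n+1}/\ell_n \to \infty$.
We call its levels \emph{$n$-levels}, and we call a passage of an orbit through it an \emph{$n$-block}.
Code the points of the initial tower by $0$ and the spacers by $1$.
Every $n$-block is then coded by the same word $w_n$.
Splitting the $n$-levels into residue classes modulo $r$ shows that $T^r$ has rank at most $r$.
In view of Corollary~\ref{c:JK}, it is enough to prove the assertion about models.

We begin with a standard property of mixing rank one transformations.

\begin{claim}\label{cl:words}
There is $c > 0$ such that, for every $\epsilon > 0$ and all large $n$, two factors of $w_n$ of the same length, at least $\epsilon \ell_n$, which start at different positions differ in a proportion at least $c$ of their letters.
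\end{claim}

Regard $\mu$ as a measure on $\{0,1\}^\ZZ$ and put $2c = \inf_{s \ne 0} \mu(x_0 \ne x_s)$, which is positive by mixing.
Suppose that the claim fails along a sequence of $n$.
Let $E$ be the union of the $n$-levels of the first factor and let $s$ be the difference of the two positions.
We may assume that $s$ is constant or that $|s| \to \infty$.
Then $(\id, T^s)_\ast \mu$ converges to a measure $\lambda$, which is an off-diagonal measure or $\mu \times \mu$, and is ergodic for $T \times T$ in both cases.
Any limit point of $(\id, T^s)_\ast \mu(\cdot \mid E)$ is invariant and dominated by a multiple of $\lambda$, so it equals $\lambda$.
The proportion of differences thus tends to a number at least $2c$, a contradiction.

\medskip

Suppose now that $T^r$ has a model of topological rank at most $r+1$.
We get a refining and generating sequence of partitions into at most $r+1$ towers for $T^r$, with heights tending to infinity.
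We pass freely to subsequences, and asymptotic notation refers to this sequence.
We may assume that the measure of each tower converges.
Call a tower \emph{large} if the limit is positive and \emph{small} otherwise.
Below, ``most'' means all but a proportion $o(1)$.

\begin{claim}\label{cl:large}
For a large tower of base $B$ and height $h$, there is $n \to \infty$ such that $r h \le (1 + o(1)) \ell_n$ and most of its middle level $T^{r \lfloor h/2 \rfloor} B$ lies in a single $n$-level.
\end{claim}

Put $L = r h$.
Since $\ell_{n+1}/\ell_n \to \infty$, along a subsequence we can choose $n$ so that $L/\ell_n$ is bounded below and $L/\ell_{n+1} \to 0$.
Consider the $T$-orbits of two points $x, x' \in B$ during the time interval $[0, L)$.
As the tower is large and the partitions generate, for most pairs $(x, x')$ the two codings differ at $o(L)$ times, and both orbits spend $o(L)$ time outside the $n$-blocks.

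The ends of the $n$-blocks of the two orbits cut $[0, L)$ into $O(L/\ell_n)$ intervals.
Those shorter than $\epsilon \ell_n$ have total length $O(\epsilon L)$.
By Claim~\ref{cl:words}, the longer ones on which the two orbits are in different $n$-levels have total length $o(L)$.
Letting $\epsilon$ tend to $0$ slowly, we see that for most pairs the two orbits are in the same $n$-level at most times.

On the other hand, the points within time $L$ of a given range of $O(L)$ consecutive $(n+1)$-levels form a set of measure $O(L/\ell_{n+1}) = o(1)$.
So, for most pairs, neither orbit segment meets the last column of the $n$th tower, and no column is met by both.
For such a pair, suppose that two $n$-blocks of $x$, in columns $i$ and $i+k$ with $k \ge 1$, are simultaneous with $n$-blocks of $x'$, in columns $i'$ and $i' + k'$.
Then
\[
k \ell_n + k i + \binom{k}{2} = k' \ell_n + k' i' + \binom{k'}{2}.
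\]
The spacer terms are at most $n^2 < \ell_n$, so $k = k'$ and $i = i'$, which is excluded.
Hence the times at which the orbits are in the same $n$-level form one interval, of length at most $\ell_n$.
This interval fills most of $[0, L)$.
Therefore $L \le (1 + o(1)) \ell_n$, and for most pairs the two orbits are in the same $n$-level at time $r \lfloor h/2 \rfloor$.
The claim follows.

\medskip

By Claim~\ref{cl:large}, a large tower satisfies $\mu(B) \le (1 + o(1))/\ell_n$, and so it has measure at most $1/r + o(1)$.
Thus at least $r$ towers are large and at most one is small.
Let $h_\ast$ be the height of the small tower, if there is one.

Let $n$ be the least of the indices attached to the large towers, and let $\cU$ be the set of large towers with this index.
Their bases have measure of order $1/\ell_n$, while the other large towers have bases of measure $o(1/\ell_n)$.
For $u \in \cU$, let $a_u \in [0, \ell_n)$ be the number of the $n$-level given by Claim~\ref{cl:large}.
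Fix $u \in \cU$ with $a_u$ maximal.

Follow a point of the middle level of $u$ under $T^r$ until it reaches the middle level of the next large tower $u'$.
This map is injective and preserves the measure.
So, for most points, $u' \in \cU$, the path goes from the $n$-level $a_u$ to the $n$-level $a_{u'}$, and it spends time $o(\ell_n)$ in the small tower.
Counted in iterates of $T$, its duration is at most $(1 + o(1)) \ell_n$, and the residue of the duration modulo $h_\ast$ depends only on $u'$.
If there is no small tower, the duration itself depends only on $u'$.

Since $a_{u'} \le a_u$, the path ends one or two $n$-blocks after the one in which it starts.
If it starts in column $i < n - 1$, its duration is therefore
\[
a_{u'} - a_u + \ell_n + i \qquad \text{or} \qquad a_{u'} - a_u + 2 \ell_n + 2i + 1.
\]
It follows that $i$ lies in at most $3(r+1)$ residue classes modulo $h_\ast$, or takes at most $2(r+1)$ values if there is no small tower.
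As $h_\ast$ and $n$ tend to infinity, these columns and the last two make up a part of measure $o(1/\ell_n)$ of the $n$-level $a_u$.
But this part contains most of the middle level of $u$, whose measure has order $1/\ell_n$.
This contradiction ends the proof.
\end{proof}

\end{document}
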